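\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand\N{\mathbb N}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}
\newcommand\EE{\mathbb E}
\newcommand\A{\mathcal A}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Mat{Mat}
\DeclareMathOperator\Prim{Prim}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\tr{tr}

\begin{document}

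\title{The ideal structure of C$^*$-algebras of unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a lattice $\Gamma$ in a connected linear Lie group $G$ and a subgroup $H\subset G$ generated by unipotent one-parameter subgroups, we show that the theorems of Ratner and Mozes--Shah hold for the ideals and traces of $\Gamma\ltimes_r C_0(G/H)$. Every primitive ideal is the kernel of exactly one normalized extremal trace, and this trace is defined by a homogeneous measure on a torus bundle over an orbit closure. Pointwise convergence of such traces forces convergence of the norms in the corresponding quotients, and this determines the Jacobson topology. We assume neither arithmeticity of $\Gamma$ nor amenability of the action or of its stabilizers. As examples we consider the actions of $\SL_d(\Z)$ on $\SL_d(\R)/U_d(\R)$ and on $\R^d\setminus\{0\}$.
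\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma$ be a lattice in a connected Lie group $G$, and let $H\subset G$ be generated by unipotent one-parameter subgroups. By the theorems of Ratner~\cite{R1,R2}, the orbit closures and the ergodic probability measures for the action of $H$ on $\Gamma\backslash G$ are homogeneous, and they are in bijection with each other. Mozes and Shah~\cite{MS} proved that when such measures converge, so do their supports. Up to Morita equivalence, the C$^*$-algebra of this system is
$$
A=\Gamma\ltimes_r C_0(G/H).
$$
Closed invariant sets and invariant measures define ideals and traces of $A$, but usually only a small part of them, because the stabilizers can be large. For instance, when $H=G$ there is a single orbit, while $A=C^*_r(\Gamma)$. The goal of this paper is to extend these rigidity theorems from sets and measures to ideals and traces.

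For amenable actions, the primitive ideals of a crossed product are induced from stabilizers~\cite{Sau,GR,IW}. The Jacobson topology was described by Glimm~\cite{Gl} for continuously varying stabilizers, by Williams~\cite{Wi} for abelian groups, and by Echterhoff and Emerson~\cite{EE} for proper actions. Christensen and Neshveyev did this for amenable \'etale groupoids with abelian isotropy~\cite{CN1}, and then with isotropy of local polynomial growth~\cite{CN2}. The last result applies to $A$ when $H$ is unipotent. It translates the problem into a dynamical one, namely, to find the closures of invariant sets of pairs consisting of a subgroup and a primitive ideal of its C$^*$-algebra. In \cite[Section~5]{CN2} this problem is solved, by a case by case analysis, for $\Gamma=\SL_3(\Z)$ and the group $H=U_3(\R)$ of unipotent upper triangular matrices. As far as we know, it has remained open in higher dimensions. When $H$ has a semisimple part, the action is not amenable, the stabilizers may contain free groups, and none of the above results applies.

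In order to state our results, note that a densely defined lower semicontinuous trace $\tau$ on $A$ determines an $H$-invariant measure on $\Gamma\backslash G$. We call $\tau$ a \emph{character} if it is extremal and this measure has total mass one. We call $\tau$ \emph{homogeneous} if it is induced from a trace of the form
$$
fu_\gamma\mapsto 1_E(\gamma)\int f(x)\tr\sigma(\gamma)\,d\nu(x,\sigma).
$$
Here $E\subset\Gamma$ is virtually nilpotent, $\sigma$ runs through a finite union of tori of finite dimensional representations of $E$, and $\nu$ comes from the invariant measure on a closed orbit in a finite volume homogeneous space. See Definition~\ref{def:homogeneous} for details.

\begin{mainthm}\label{thm:A}
Assume $G\subset\GL_d(\R)$ is a closed connected subgroup, $\Gamma\subset G$ is a lattice and $H\subset G$ is generated by one-parameter groups of unipotent matrices. Then $\tau\mapsto\ker\tau$ is a bijection between the characters and the primitive ideals of $A=\Gamma\ltimes_rC_0(G/H)$. Every character is homogeneous, and every primitive ideal is induced from a finite dimensional representation of a virtually nilpotent subgroup of a stabilizer.
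\end{mainthm}

Bijections between characters and primitive ideals were established by Pukanszky for connected Lie groups~\cite{Pu}, and by Howe and Kaniuth for finitely generated nilpotent groups~\cite{Ho,Ka}. For $H=G$, Theorem~\ref{thm:A} gives such a bijection for the reduced C$^*$-algebra of every lattice in a linear group generated by unipotent one-parameter subgroups. This case interpolates between Howe's theorem and the simplicity and uniqueness of trace for lattices in adjoint semisimple groups~\cite{BCH}.

The second result describes the topology. We equip the set of traces with the topology of pointwise convergence on the elements $fu_\gamma$, where $f\in C_c(G/H)$ and $\gamma\in\Gamma$.

\begin{mainthm}\label{thm:B}
Under the same assumptions, every sequence of characters of $A$ has a subsequence converging to a trace. If characters $\tau_n$ converge to $\tau$, then $\tau$ is either zero or homogeneous, and
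$$
\|a+\ker\tau_n\|\to\|a+\ker\tau\|\quad\text{for all}\quad a\in A.
$$
Consequently, for any set $\Sigma$ of characters and any $P\in\Prim A$, the following conditions are equivalent:
\begin{enumerate}
\item $P$ belongs to the closure of $\{\ker\tau:\tau\in\Sigma\}$ in $\Prim A$;
\item the closure of $\Sigma$ contains a trace $\tau$ such that $\ker\tau\subset P$.
\end{enumerate}
\end{mainthm}

Thus weak convergence of characters is automatically strong, and limits in $\Prim A$ can be found by computing limits of scalar integrals. Both theorems are specific to the homogeneous setting. We do not address the questions about general groupoids raised in \cite[Section~4.4]{CN2}.

Several ideas in the proofs come from earlier work. Ratner's theorem is applied to a bundle of dual tori, for the group $\R^2\rtimes\SL_2(\R)$, in \cite[Section~5.2]{CN2}. Bekka and Francini~\cite{BF} used it to classify the characters of algebraic groups over number fields. Reduction to the FC-center of a quotient is a standard device in character theory of nilpotent and polycyclic groups~\cite{Ho,CM,LV}, and dynamics of arithmetic groups on characters of their amenable radicals is studied in~\cite{BV}. The semisimple part is removed by the boundary methods of~\cite{KK,BKKO,Ke}. For crossed products by C$^*$-simple groups these methods were known to give the traces and the maximal ideals~\cite{BK}. Homogeneity is what allows us to reach all primitive ideals and their limits.

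\smallskip

The paper is organized as follows. Section~\ref{sec:prelim} collects what we need about traces and unipotent flows. In Section~\ref{sec:groups} we prove vanishing results for positive definite functions. In Section~\ref{sec:homogeneous} we construct the torus bundles and the homogeneous traces. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:main}, and Section~\ref{sec:examples} contains examples.

\section{Preliminaries}\label{sec:prelim}

Throughout the paper $G$, $\Gamma$ and $H$ are as in Theorem~\ref{thm:A}. The group $H$ is the identity component of a real algebraic group, and its radical $U$ is unipotent, see~\cite[Section~2]{Sh}. In particular, $H$ is closed and unimodular, and $H/U$ is semisimple with finite center. Denote by $H_a\subset H$ the preimage of this center. Then $H/H_a$ is a linear group. Being a finite union of cosets of $U$, the group $H_a$ is the zero set of a polynomial on $\Mat_d(\R)$. We put
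$$
H^g:=gHg^{-1},\qquad H_a^g:=gH_ag^{-1}.
$$
A matrix group is \emph{virtually unipotent} if it has a finite index subgroup consisting of unipotent matrices. Discrete virtually unipotent groups are finitely generated and virtually nilpotent~\cite[Chapter~II]{Rag}, so they satisfy the ascending chain condition on subgroups.

\subsection{Crossed products, traces and induction}
For a subgroup $\Lambda\subset\Gamma$, put $A_\Lambda:=\Lambda\ltimes_rC_0(G/H)\subset A$. Let $\A_\Lambda$ be the linear span of the elements $fu_\gamma$ with $f\in C_c(G/H)$ and $\gamma\in\Lambda$, and let $\EE_\Lambda\colon A\to A_\Lambda$ be the canonical faithful conditional expectation. Ideals are closed and two-sided. The \emph{support} of an ideal $P\subset A_\Lambda$ is the set of common zeros of $P\cap C_0(G/H)$.

\begin{lemma}\label{lem:exact}
Assume $E\subset\Lambda$ is an amenable normal subgroup and $J\subset A_E$ is a $\Lambda$-invariant ideal. Then the ideal of $A_\Lambda$ generated by $J$ is $\{a:\EE_E(a^*a)\in J\}$.
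\end{lemma}

\begin{proof}
By \cite[Theorem~5.1]{Ex}, the corresponding statement holds in any C$^*$-algebra graded by an exact group and having a faithful conditional expectation onto the unit fiber. Our algebra is graded by $\Lambda/E$, with unit fiber $A_E$. Linear groups are exact~\cite{GHW}, the algebra $C^*_r(\Lambda/E)$ is a quotient of $C^*_r(\Lambda)$, and exactness passes to quotients of C$^*$-algebras~\cite[Section~9.4]{BO}. Hence $\Lambda/E$ is exact.
\end{proof}

By a \emph{trace} we mean a densely defined lower semicontinuous tracial weight, see~\cite[\S6]{Di}. A trace $\tau$ on $A_\Lambda$ is finite on $\A_\Lambda$, and $\A_\Lambda$ is dense in the space of its GNS-representation $\pi_\tau$. We put $\ker\tau:=\{a:\tau(a^*a)=0\}=\ker\pi_\tau$. A nonzero trace is \emph{extremal} if it majorizes only its own multiples. Then $\pi_\tau(A_\Lambda)''$ is a factor, so $\ker\tau$ is prime, hence primitive by separability.

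Fix a Haar measure on $H$. For $\phi\in C_c(G)$, let $\phi^H(yH):=\int_H\phi(yh)\,dh$. The functional $\phi\mapsto\tau(\phi^H)$ is a left $\Lambda$-invariant measure on $G$. It descends to an $H$-invariant measure $\mu_\tau$ on $\Lambda\backslash G$, whose total mass we call the \emph{mass} of $\tau$. A \emph{character} is an extremal trace of mass one. Since invariant Borel subsets of $G/H$ define central projections in $\pi_\tau(A_\Lambda)''$, the measure $\mu_\tau$ of a character is ergodic.

Let $\Lambda'\subset\Lambda$ be a subgroup. Fix coset representatives and, for $a\in A_\Lambda$, put
\begin{equation}\label{eq:matrix}
a_{\gamma\delta}:=\EE_{\Lambda'}(u_\gamma^*au_\delta)\qquad(\gamma,\delta\in\Lambda/\Lambda').
\end{equation}
A representation $\pi$ of $A_{\Lambda'}$ induces the representation $a\mapsto(\pi(a_{\gamma\delta}))_{\gamma,\delta}$ of $A_\Lambda$. A trace $\tau$ of finite mass on $A_{\Lambda'}$ induces the trace
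$$
(\Ind^\Lambda_{\Lambda'}\tau)(a):=\sum_{\gamma\in\Lambda/\Lambda'}\tau(a_{\gamma\gamma}).
$$
Its measure is the image of $\mu_\tau$ in $\Lambda\backslash G$, so the mass is unchanged. Its kernel is that of the representation induced from $\pi_\tau$.

\begin{defn}
Let $P\subset A_\Lambda$ be a proper ideal. Assume $p$ is a projection in the multiplier algebra of $A_\Lambda/P$ that commutes with the image of $A_{\Lambda'}$, and the projections $u_\gamma pu_\gamma^*$, $\gamma\in\Lambda/\Lambda'$, are mutually orthogonal and add up to $1$ strictly. Then we call $P':=\{a\in A_{\Lambda'}:p(a+P)=0\}$ a \emph{reduction} of $P$ to $\Lambda'$.
\end{defn}

\begin{lemma}\label{lem:reduction}
In this setting the matrices \eqref{eq:matrix} define an isomorphism
$$
A_\Lambda/P\cong(A_{\Lambda'}/P')\otimes\mathcal K(\ell^2(\Lambda/\Lambda')).
$$
In particular, $P'$ is primitive if $P$ is, and induction is a bijection between the characters with kernel $P'$ and those with kernel $P$. If $u_\gamma=1$ modulo $P$, then $\gamma\in\Lambda'$ and $u_\gamma=1$ modulo $P'$.
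\end{lemma}

\begin{proof}
For $\gamma\notin\Lambda'$ we have $pu_\gamma p=0$. This gives the last statement and shows that $pap=p\EE_{\Lambda'}(a)$, so $p(A_\Lambda/P)p\cong A_{\Lambda'}/P'$. The matrix units $u_\gamma pu_\delta^*$ then give the isomorphism. It turns induction of traces into tensoring with the operator trace.
\end{proof}

A reduction of a reduction is again a reduction. In practice $p$ will arise as follows. We will have a $\Lambda$-invariant subalgebra $C_0(\Omega)\subset A_\Lambda/P$ containing the image of $C_0(G/H)$, and a clopen subset of $\Omega$ with stabilizer $\Lambda'$ whose translates form a partition of $\Omega$. Then $p$ is the characteristic function of this subset.

\subsection{Unipotent flows}
Let $W$ be the quotient of a connected Lie group by a lattice, with the group acting on the right. A subset $Y\subset W$ is \emph{homogeneous} if it is a closed orbit of a closed connected subgroup $L$ and carries an $L$-invariant probability measure $\mu_Y$. Such a set is an analytic submanifold, and it determines $L$ and $\mu_Y$. In the next two theorems $S$ and $S_n$ are subgroups generated by $\Ad$-unipotent one-parameter subgroups.

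\begin{thm}[Ratner~\cite{R1,R2}]\label{thm:ratner}
Every ergodic $S$-invariant probability measure on $W$ equals $\mu_Y$ for a homogeneous set $Y$. The closure $Y$ of every $S$-orbit is homogeneous, and $\mu_Y$ is $S$-invariant and ergodic.
\end{thm}

\begin{thm}[Dani--Margulis, Mozes--Shah]\label{thm:MS}
Assume $Y_n$ is the closure of an $S_n$-orbit and all the sets $Y_n$ meet one compact set. Then, after passing to a subsequence, there are a homogeneous set $Y$ and group elements $k_n\to e$ such that $\mu_{Y_n}\to\mu_Y$ weakly and $Y_n\subset Yk_n$ for all $n$.
\end{thm}

Here tightness of the measures follows from \cite[Theorem~6.1]{DM}, and the rest is \cite[Theorem~1.1]{MS}. These results are stated for one-parameter groups, which is enough, since each $\mu_{Y_n}$ is ergodic for some $\Ad$-unipotent one-parameter subgroup~\cite[Section~2]{MS}.

We write homogeneous subsets of $\Gamma\backslash G$ as $\Gamma Fg$, where $F$ is closed and connected and $\Gamma\cap F$ is a lattice in $F$. The cosets $\gamma F$, $\gamma\in\Gamma/(\Gamma\cap F)$, form a locally finite family in $G$. Since $H$ is connected, it follows that $H^g\subset F$ as soon as $\Gamma Fg$ contains an $H$-orbit.

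We will also use the following elementary fact.

\begin{lemma}\label{lem:zeros}
Let $O$ be a connected analytic manifold and $C\subset O$ be compact. Assume measures $m_n$ on $O$ converge vaguely to an absolutely continuous measure $m$, and $p_n$ are nonzero elements of a fixed finite dimensional space of analytic functions on $O$. Then $m_n(C\cap\{p_n=0\})\to0$.
\end{lemma}

\begin{proof}
It is enough to prove this along a subsequence of any given subsequence. After rescaling we may therefore assume that $p_n\to p\ne0$. For every $\eps>0$, the upper limit in question is then at most $m(C\cap\{|p|\le\eps\})$. This tends to $m(C\cap\{p=0\})=0$ as $\eps\to0$.
\end{proof}

\section{Positive definite functions on linear groups}\label{sec:groups}

\subsection{The semisimple part}
For a closed connected subgroup $F\subset G$, let $F^+$ be the normal subgroup generated by the unipotent one-parameter subgroups of $F$. We call a pair $(F,\Lambda)$ \emph{admissible} if $\Lambda\subset\Gamma\cap F$ is a lattice in $F$ and $\Lambda F^+$ is dense in $F$. As $F$ is connected, this property passes to finite index subgroups of $\Lambda$. The following is Furstenberg's form of the Borel density theorem.

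\begin{lemma}\label{lem:borel}
Assume $(F,\Lambda)$ is admissible and we are given a finite dimensional representation of $F$ in which unipotent one-parameter subgroups act unipotently. Then every $\Lambda$-invariant subspace is $F$-invariant.
\end{lemma}

\begin{proof}
The subspace defines an equivariant map from $F/\Lambda$ into a Grassmannian. Therefore it lies in the support of an $F$-invariant probability measure. Recurrent points of a unipotent flow on a Grassmannian are fixed, so by Poincar\'e recurrence $F^+$ fixes this support pointwise. Hence the stabilizer of the subspace contains $\overline{\Lambda F^+}=F$.
\end{proof}

For $g\in G$ such that $H^g\subset F$, consider the closed set $X_g:=Fg/H\subset G/H$ and the group
\begin{equation}\label{eq:R}
R_g:=\Lambda\cap\bigcap_{y\in F}H_a^{yg}.
\end{equation}
This is a virtually unipotent normal subgroup of $\Lambda$ that acts trivially on $X_g$.

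\begin{lemma}\label{lem:averaging}
Assume $(F,\Lambda)$ is admissible, $H^g\subset F$ and $K\subset\Lambda$ is a normal subgroup acting trivially on $X_g$. Then every nonempty closed convex $K$-invariant set $\mathcal S$ of states on $C^*_r(K)$ contains a state vanishing on $K\setminus R_g$.
\end{lemma}

\begin{proof}
Let $Q$ be the amenable radical of $K$. It is normal in $\Lambda$, and its Zariski closure $\bar Q\subset\GL_d(\R)$ is virtually solvable by the Tits alternative~\cite{Ti}. Applying Lemma~\ref{lem:borel} to the spaces of polynomials of bounded degree that vanish on $Q$, we see that $F$ normalizes $\bar Q$. Thus, for every $y\in F$, the group $\bar Q\cap H^{yg}$ is a virtually solvable normal subgroup of $H^{yg}$, so it is contained in $H_a^{yg}$. Since $K\subset H^{yg}$, we get $Q\subset R_g$. On the other hand, $K\cap H_a^g$ is an amenable normal subgroup of $K$. Therefore
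$$
Q=K\cap R_g=K\cap H_a^g.
$$
It follows that $K/Q\subset H^g/H^g_a$ is a linear group with trivial amenable radical. By \cite[Theorems~1.1 and~1.6]{BKKO} it acts freely on its Furstenberg boundary $\partial$, which is also the Furstenberg boundary of $K$.

We now argue as in~\cite{Ke}, using the properties of $\partial$ from \cite[Section~2]{BKKO}. There is a continuous equivariant map $\partial\to\mathcal S$, and it defines an equivariant unital positive map $C^*_r(K)\to C(\partial)$. By $K$-injectivity of $C(\partial)$ the latter extends to $K\ltimes_rC(\partial)$. By rigidity the extension is the identity on $C(\partial)$, so it is a $C(\partial)$-bimodule map. Hence it kills $u_\gamma$ whenever $\gamma$ has no fixed points in $\partial$, that is, for all $\gamma\notin Q$.
\end{proof}

\subsection{The nilpotent part}
We need a uniform version of the fact that faithful characters of finitely generated nilpotent groups vanish off the FC-center~\cite{Ho,CM}.

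\begin{lemma}\label{lem:nilpotent}
Let $R$ be a countable group with a torsion-free nilpotent normal subgroup $N$. Let $E\subset R$ be the centralizer of $N$ and $M=E\cap N$ be the center of $N$. Given $r\in R\setminus E$ and $\eps>0$, there is a finite set $\Phi\subset M\setminus\{e\}$ with the following property. If $\psi$ is a positive definite function on $R$ that is invariant under conjugation by $N$, restricts to a homomorphism $M\to\T$ and satisfies $\psi(b)\ne1$ for all $b\in\Phi$, then $|\psi(r)|<\eps$.
\end{lemma}

\begin{proof}
Otherwise we can find functions $\psi_n$ with the first two properties such that $\psi_n\to\psi$ pointwise, $\psi(r)\ne0$ and, for every $b\in M\setminus\{e\}$, we have $\psi_n(b)\ne1$ for large $n$. Let $M=N_1\subset\dots\subset N_c=N$ be the upper central series, and put $N_{c+1}:=R$. We get a contradiction by showing inductively that $\psi=0$ on $N_i\setminus E$. For $i=1$ this set is empty.

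Take $i\ge2$ and $s\in N_i\setminus E$. Since roots in $N$ are unique, $s$ does not centralize any finite index subgroup of $N$. Thus it has infinitely many different $N$-conjugates $sc_j$, and $c_j\in N_{i-1}$. Assume first that $c_j=c_kb$ for some $j\ne k$ and $b\in M$. As $|\psi_n(b)|=1$, we have
$$
\psi_n(s)=\psi_n(sc_kb)=\psi_n(s)\psi_n(b),
$$
so $\psi(s)=0$. In the remaining case $c_k^{-1}c_j\in N_{i-1}\setminus E$ for all $j\ne k$. Then the vectors $\pi_\psi(sc_j)\xi_\psi$ in the GNS-representation of $\psi$ are orthonormal. They all have inner product $\psi(s)$ with $\xi_\psi$, so again $\psi(s)=0$.
\end{proof}

\section{Homogeneous traces}\label{sec:homogeneous}

In this section we fix an admissible pair $(F,\Lambda)$ and normal subgroups $D\subset E$ of $\Lambda$ such that $E$ is virtually unipotent. Put $V:=\Hom(E/D,\R)$.

\subsection{Bundles of dual tori}

\begin{lemma}\label{lem:V}
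The action of $\Lambda$ on $V$ extends to a representation of $F$ in which unipotent one-parameter subgroups act unipotently.
\end{lemma}

\begin{proof}
The identity component of the Zariski closure of $E$ is a unipotent group $\exp\mathfrak e$ normalized by $\Lambda$. Its intersection with $E$ is a lattice in it and has finite index in $E$. By Malcev's theorem~\cite[Chapter~II]{Rag}, real-valued homomorphisms on this lattice extend uniquely to $\exp\mathfrak e$. This gives a $\Lambda$-equivariant embedding $V\subset\mathfrak e^*$. It remains to apply Lemma~\ref{lem:borel}, first to $\mathfrak e\subset\Mat_d(\R)$ and then to $V\subset\mathfrak e^*$.
\end{proof}

From now on assume also that $E/D$ has a torsion-free central subgroup $M/D$ of finite index, with $M$ normal in $\Lambda$. Let $T$ be the unitary dual of $E/D$. The space $V$ acts on $T$ by $\sigma\mapsto\sigma\otimes e^{2\pi iv}$. The transfer homomorphism shows that the restriction map $V\to\Hom(M/D,\R)$ is bijective. Hence the irreducible representations in which $M$ acts by $e^{2\pi iv}$ are exactly the representations $\sigma_0\otimes e^{2\pi iv}$ with $\sigma_0\in\widehat{E/M}$. Therefore $C^*(E/D)$ is the section algebra of a locally trivial bundle over the torus $\widehat{M/D}$ with fiber $C^*(E/M)$. In particular, $T$ is a finite covering of this torus, its components are the $V$-orbits, and the center of $C^*(E/D)$ is $C(T)$.

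The group $\tilde F:=V\rtimes F$ acts on $F\times T$ on the right, and $\Lambda$ acts on the left, by
\begin{equation}\label{eq:action}
(y,\sigma)(v,y'):=(yy',\sigma\otimes e^{2\pi i\,yv}),\qquad \gamma(y,\sigma):=(\gamma y,\sigma(\gamma^{-1}\cdot\gamma)).
\end{equation}
These actions commute. They preserve the product of a Haar measure on $F$ and the lift to $T$ of the Haar measure on $\widehat{M/D}$. The $\tilde F$-orbits are open and have discrete stabilizers. It follows that
$$
W:=\Lambda\backslash(F\times T)
$$
is a finite disjoint union of quotients of $\tilde F$ by lattices. By Lemma~\ref{lem:V}, unipotent one-parameter subgroups of $F$ are $\Ad$-unipotent in $\tilde F$. So Theorems~\ref{thm:ratner} and~\ref{thm:MS} apply to the action on $W$ of any conjugate of $H$ contained in $F$.

Let $Y\subset W$ be a homogeneous set that projects onto $\Lambda\backslash F$, with group $L\subset\tilde F$. Then the image of $L$ in $F$ has countable index, so it is all of $F$. Let $Z\subset F\times T$ be the preimage of $Y$ and $m$ be the lift of $\mu_Y$ to $Z$. The components of $Z$ are $L$-orbits. They are permuted transitively by $\Lambda$, and each of them projects onto $F$. As $T$ is compact, there are only finitely many of them.

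\subsection{Traces associated with torus bundles}
Fix $g\in G$ such that $H^g\subset F$ and $E\subset R_g$. Since $E$ is amenable and acts trivially on $X_g$, the algebra
$$
B_g:=C_0(X_g)\otimes C^*(E/D)
$$
is a quotient of $A_E$. Its spectrum is $X_g\times T$ and its center is $C_0(X_g\times T)$. The map
$$
q_g\colon F\times T\to X_g\times T,\qquad q_g(y,\sigma):=(ygH,\sigma),
$$
is the quotient map for the action of $H^g$. Through this map, $\Lambda$-invariant closed sets and Radon measures on $X_g\times T$ correspond to $H^g$-invariant ones on $W$. The correspondence respects orbit closures and ergodicity.

For $z=(x,\sigma)\in X_g\times T$, let $\tau_z$ be the state on $A_\Lambda$ obtained by composing $\EE_E$ with the normalized trace of the representation $z$ of $A_E$. Thus
$$
\tau_z(fu_\gamma)=1_E(\gamma)f(x)\tr\sigma(\gamma).
$$

\begin{defn}\label{def:homogeneous}
Let $Y\subset W$ be an $H^g$-invariant homogeneous set that projects onto $\Lambda\backslash F$. Let $\nu$ be the measure on $\Omega:=q_g(Z)$ corresponding to $\mu_Y$. Put
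$$
\tau_Y:=\int_\Omega\tau_z\,d\nu(z).
$$
A trace on $A$ is \emph{homogeneous} if it equals $\Ind^\Gamma_\Lambda\tau_Y$ for some $F$, $\Lambda$, $D$, $E$, $g$ and $Y$ as above.
\end{defn}

The weight $\tau_Y$ is the composition of $\EE_E$ with a $\Lambda$-invariant trace on $A_E$, so it is a trace. It has mass one, and
\begin{equation}\label{eq:tauY}
\tau_Y(\phi^Hu_\gamma)=1_E(\gamma)\int_Z\phi(yg)\tr\sigma(\gamma)\,dm(y,\sigma)\qquad(\phi\in C_c(G),\ \gamma\in\Lambda).
\end{equation}

\begin{lemma}\label{lem:kernel}
The ideal $\ker\tau_Y$ is generated by the ideal $J\subset A_E$ with hull $\Omega$. If $z\in\Omega$ has dense $\Lambda$-orbit, then $\ker\tau_Y$ is the kernel of the representation induced from $z$.
\end{lemma}

\begin{proof}
Since $\supp\nu=\Omega$, we have $\ker\tau_Y=\{a:\EE_E(a^*a)\in J\}$, and Lemma~\ref{lem:exact} applies. The induced representation kills $a$ if and only if $\EE_E(a^*a)$ vanishes on the orbit of $z$.
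\end{proof}

The next lemma is a variant of the disintegration of traces in~\cite{Ne}.

\begin{lemma}\label{lem:density}
Assume $\tau$ is a trace on $A_\Lambda$ whose restriction to $A_E$ factors through $B_g$. Let $\nu_\tau$ be the corresponding $\Lambda$-invariant measure on $X_g\times T$, and let $K\subset\Lambda$ be the subgroup acting trivially on $\supp\nu_\tau$. Then there is a measurable family of states $\psi_z$ on $C^*_r(\Lambda)$ such that
$$
\tau(hu_\gamma)=\int h(z)\psi_z(\gamma)\,d\nu_\tau(z)\qquad(h\in C_c(X_g\times T),\ \gamma\in\Lambda).
$$
For almost every $z=(x,\sigma)$, the function $\psi_z$ is invariant under conjugation by $K$, vanishes off the stabilizer of $z$ and equals $\tr\sigma$ on $E$. If $\tau$ is extremal, then $\nu_\tau$ is ergodic.
\end{lemma}

\begin{proof}
For $h\ge0$, the functional $a\mapsto\tau(ha)=\tau(h^{1/2}ah^{1/2})$ on $C^*_r(\Lambda)$ is positive and has norm $\int h\,d\nu_\tau$. By the Radon--Nikodym theorem and separability we get the states $\psi_z$. They are $K$-invariant, since $u_k$ commutes with $h$ modulo $\ker\tau$ for $k\in K$. If $\gamma$ moves $\supp h$ off itself, then $h^{1/2}u_\gamma h^{1/2}=0$, which gives the vanishing property.

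As $E\subset K$, the restriction of $\psi_z$ to $E$ is a tracial state on $C^*(E/D)$. On the center $C(T)$ it is, almost surely, the evaluation at $\sigma$. So it equals $\tr\sigma$. Finally, invariant Borel subsets of $X_g\times T$ define central projections in $\pi_\tau(A_\Lambda)''$.
\end{proof}

\section{The primitive spectrum}\label{sec:main}

We will use the previous section in the following way. Given normal subgroups $D\subset R$ of $\Lambda$, with $R$ virtually unipotent, choose a characteristic torsion-free nilpotent subgroup $N/D$ of finite index in $R/D$. Define $E$ and $M$ by
\begin{equation}\label{eq:E}
E/D:=\text{the centralizer of }N/D\text{ in }R/D,\qquad M/D:=\text{the center of }N/D.
\end{equation}
These groups satisfy the assumptions of Section~\ref{sec:homogeneous}. If $R\subset R_g$, then both $E$ and $N$ act trivially on $X_g\times T$.

\subsection{Primitive ideals and characters}

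\begin{proof}[Proof of Theorem~\ref{thm:A}]
Kernels of characters are primitive. Let $P\subset A$ be a primitive ideal. By Lemmas~\ref{lem:reduction} and~\ref{lem:kernel} it suffices to find a reduction of $P$ that is the kernel of a unique character, and to show that this character is of the form $\tau_Y$, with $Y$ the closure of an $H^g$-orbit.

\smallskip
\emph{Step 1: reduction.} Since $P$ is prime, its support is not the union of two proper closed invariant subsets. By the Baire category theorem it is an orbit closure. By Theorem~\ref{thm:ratner} we can write it as $\Gamma Fg/H$. Put $\Lambda:=\Gamma\cap F$. Some set $\Lambda yH^g\subset\Lambda F^+y$ is dense in $F$, so $(F,\Lambda)$ is admissible. The clopen subset $X_g$ of the support defines a reduction of $P$ to $\Lambda$ with support $X_g$. Let $R:=R_g$.

Consider all reductions $P'$ of $P$ to finite index subgroups $\Lambda'\subset\Lambda$ that have support $X_g$. By the ascending chain condition we can choose one for which the group
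$$
D:=\{r\in R\cap\Lambda':u_r=1\text{ modulo }P'\}
$$
is maximal. This group is normal in $\Lambda'$. We replace $P$, $\Lambda$, $R$ by $P'$, $\Lambda'$, $R\cap\Lambda'$ and define $N$, $E$, $M$ by~\eqref{eq:E}.

The hull $\Omega$ of $P\cap A_E$ is a closed invariant subset of $X_g\times T$ that projects onto $X_g$. As $P$ is prime, $\Omega$ is again an orbit closure. By Theorem~\ref{thm:ratner}, applied now to $W$, we have $\Omega=q_g(Z)$, where $Z$ is the preimage of a homogeneous set $Y\subset W$. The corresponding measure $\nu$ on $\Omega$ is ergodic.

A component of $\Omega$ defines a further reduction of $P$, to the stabilizer of this component. The stabilizer has finite index and contains $E$ and $N$. The support of the reduction is still $X_g$, so by maximality and Lemma~\ref{lem:reduction} the group $D$ does not change. Passing to this reduction, and keeping $N$, $E$ and $M$, we may assume that $Z$ is connected.

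\smallskip
\emph{Step 2: generic points.} Let $K$ be the kernel of the action of $\Lambda$ on $\Omega$. We call $z=(x,\sigma)\in\Omega$ generic if its stabilizer is $K$ and $\sigma(b)\ne1$ for all $b\in M\setminus D$. For such $b$ we have $u_b\ne1$ modulo $P$, so the equation $\sigma(b)=1$ does not hold identically on $\Omega$. The same is true of the equation $\gamma z=z$ for $\gamma\notin K$. Each of these countably many equations defines a proper analytic subset of the connected manifold $Z$. Therefore $\nu$-almost every point is generic.

We claim that generic points have the following property.
\begin{itemize}
\item[($*$)] If $\mathcal S$ is a nonempty closed convex $K$-invariant set of states on $C^*_r(K)$, all equal to $\tr\sigma$ on $E$, then $\mathcal S$ contains $1_E\tr\sigma$.
\end{itemize}
Indeed, by Lemma~\ref{lem:averaging} the states in $\mathcal S$ that vanish on $K\setminus R$ form a nonempty compact convex invariant set. The amenable group $N\subset K$ has a fixed point $\psi$ in it. Extend $\psi|_{K\cap R}$ by zero to $R$ and apply Lemma~\ref{lem:nilpotent} to $R/D$. Since $z$ is generic, we conclude that $\psi$ vanishes off $E$.

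\smallskip
\emph{Step 3: $P=\ker\tau_Y$.} We have $\ker\tau_Y\subset P$ by Lemma~\ref{lem:kernel}. For the opposite inclusion it is enough to show that $\tau_z(P)=0$ for every generic $z=(x,\sigma)$.

Consider the states $\varphi$ on $A_\Lambda/P$ that agree with $\tau_z$ on the subalgebra $A_E/(P\cap A_E)$. They form a nonempty compact convex $K$-invariant set. Each $\varphi$ is the evaluation at $z$ on $C_0(\Omega)$, so $C_0(\Omega)$ lies in its multiplicative domain. Hence $\varphi(fu_\gamma)=f(x)\varphi(u_\gamma)$, and $\varphi(u_\gamma)=0$ if $\gamma z\ne z$, that is, if $\gamma\notin K$. By ($*$), applied to the restrictions of these states to $C^*_r(K)$, one of them is $\tau_z$.

\smallskip
\emph{Step 4: uniqueness.} Assume $\tau$ is a trace on $A_\Lambda$ such that $P\subset\ker\tau$ and $\nu_\tau=\nu$. Let $\psi_z$ be as in Lemma~\ref{lem:density}. For almost every $z$ the function $\psi_z$ vanishes off $K$, and ($*$) applies to $\mathcal S=\{\psi_z|_K\}$. Thus $\psi_z=1_E\tr\sigma$ almost everywhere, and $\tau=\tau_Y$.

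Now, if $0\ne\tau\le\tau_Y$, then $\nu_\tau$ is a nonzero multiple of $\nu$ by ergodicity, so $\tau$ is a multiple of $\tau_Y$. Hence $\tau_Y$ is a character. If $\tau$ is any character with kernel $P$, then $\nu_\tau$ corresponds to an ergodic $H^g$-invariant probability measure on $W$ with support $Y$. By Theorem~\ref{thm:ratner} this measure is $\mu_Y$. Therefore $\nu_\tau=\nu$ and $\tau=\tau_Y$.
\end{proof}

\begin{cor}\label{cor:support}
For every character $\tau$ of $A$ and every $\gamma\in\Gamma$, the measure $f\mapsto\tau(fu_\gamma)$ on $G/H$ is concentrated on $\{yH:\gamma\in H_a^y\}$.
\end{cor}

\begin{proof}
This holds for $\tau_Y$, as $E\subset R_g$, and the property is preserved by induction.
\end{proof}

\begin{cor}
Every ideal of $A$ is the kernel of a trace of finite mass.
\end{cor}

\begin{proof}
For a proper ideal, take $\sum_n2^{-n}\tau_n$, where the kernels of the characters $\tau_n$ form a dense subset of its hull.
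\end{proof}

\begin{remark}
Theorem~\ref{thm:A} fails for diagonalizable flows. The geodesic flow of a closed hyperbolic surface has many ergodic measures of full support, and they define different characters with zero kernel. It also fails for full crossed products. If $H=G=\SL_2(\R)$ and $\Gamma$ is free, then $C^*(\Gamma)$ has the Cuntz algebra $\mathcal O_2$ as a quotient.
\end{remark}

\subsection{Limits of characters}
The main part of Theorem~\ref{thm:B} is the following result. It cannot be proved by applying the previous argument to the limit, since the limit need not be extremal and all its points may fail to be generic. This happens already for the Heisenberg group, when irrational central characters tend to the trivial one. We therefore carry out the reduction along the sequence.

\begin{prop}\label{prop:limit}
Every sequence of characters of $A$ has a subsequence $(\tau_n)_n$ converging to a trace $\tau$ that is zero or homogeneous and satisfies
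\begin{equation}\label{eq:limsup}
\limsup_n\|a+\ker\tau_n\|\le\|a+\ker\tau\|\qquad(a\in A).
\end{equation}
\end{prop}

\begin{proof}
We pass to subsequences without changing the notation. Put $P_n:=\ker\tau_n$. If the supports of the measures $\mu_{\tau_n}$ eventually miss every compact set, then every $a\in\A_\Gamma$ lies in $P_n$ for large $n$, and we take $\tau=0$. So we may assume that they all meet one compact set.

\smallskip
\emph{Step 1: the base.} By Theorems~\ref{thm:ratner} and~\ref{thm:MS}, we may assume that the measures $\mu_{\tau_n}$ converge to the homogeneous measure on a set $\Gamma Fg$, and $\supp\mu_{\tau_n}\subset\Gamma Fg_n$ for some $g_n\to g$. Then $H^{g_n}\subset F$, hence $H^g\subset F$. Put $\Lambda:=\Gamma\cap F$. The translate of $\mu_{\tau_n}$ by $g_n^{-1}$ is a measure on $\Lambda\backslash F$ supported on the closure of an $H^{g_n}$-orbit, so its image in $\overline{\Lambda F^+}\backslash F$ is a point mass. As these translates converge to the $F$-invariant probability measure, the pair $(F,\Lambda)$ is admissible.

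Using the sets $X_{g_n}$ we reduce the ideals $P_n$ to $\Lambda$. Here and below we keep the notation $P_n$ and $\tau_n$ for the reductions and for the characters given by Lemma~\ref{lem:reduction}.

By a diagonal argument we may assume that every $\gamma\in\Lambda$ belongs to the group $R_{g_n}$ of~\eqref{eq:R} either for all large $n$ or for only finitely many $n$. The elements of the first kind form a normal subgroup $R\subset R_g$ of $\Lambda$. It is finitely generated, so we may assume that $R\subset R_{g_n}$ for all $n$.

\smallskip
\emph{Step 2: the torus bundle.} Consider all possible choices of a subsequence, a finite index subgroup $\Lambda'\subset\Lambda$, reductions $P_n'$ of $P_n$ to $\Lambda'$, and a subgroup $D\subset R\cap\Lambda'$, normal in $\Lambda'$, such that $u_r=1$ modulo $P'_n$ for all $r\in D$ and all $n$. Make a choice with maximal $D$, and replace $P_n$, $\Lambda$, $R$ by $P_n'$, $\Lambda'$, $R\cap\Lambda'$. Then
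\begin{equation}\label{eq:maximal}
\text{for every }r\in R\setminus D\text{ we have }u_r\ne1\text{ modulo }P_n\text{ for all large }n,
\end{equation}
since otherwise we could enlarge $D$ by the conjugates of $r$. For the same reason~\eqref{eq:maximal} survives passing to further subsequences and to reductions to a finite index subgroup.

Define $N$, $E$, $M$ by~\eqref{eq:E}. The restriction of $\tau_n$ to $A_E$ factors through $B_{g_n}$. By Lemma~\ref{lem:density} it defines an ergodic $H^{g_n}$-invariant probability measure on $W$, which equals $\mu_{Y_n}$ for a homogeneous set $Y_n$. The space $W$ does not depend on $n$, and its projection onto $(\Gamma\cap F)\backslash F$ is proper. By Theorem~\ref{thm:MS} we may therefore assume that $\mu_{Y_n}\to\mu_Y$ and $Y_n\subset Yk_n$, where $Y\subset W$ is homogeneous and
$$
k_n=(v_n,y_n)\to e\quad\text{in}\quad\tilde F.
$$
The measure $\mu_Y$ is $H^g$-invariant, and its image in $(\Gamma\cap F)\backslash F$ has full support. Hence the group of $Y$ projects onto $F$, and $Y$ is as in Definition~\ref{def:homogeneous}. Let $Z_n\subset Zk_n$ be the preimage of $Y_n$ in $F\times T$, and let $m_n$ be the lift of $\mu_{Y_n}$. Then $m_n\to m$ vaguely, and the hull of $P_n\cap A_E$ is $q_{g_n}(Z_n)$.

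Let $Z^0$ be a component of $Z$. Its stabilizer in $\Lambda$ has finite index and contains $E$ and $N$. The set $Z_n\cap Z^0k_n$ is clopen in $Z_n$, hence $H^{g_n}$-invariant, and its $\Lambda$-translates form a partition of $Z_n$. It therefore defines a reduction of $P_n$ to this stabilizer. Passing to these reductions amounts to restricting $m_n$ to $Z^0k_n$ and $m$ to $Z^0$. So we may assume that $Z$ is connected.

\smallskip
\emph{Step 3: $\tau_n\to\tau_Y$ on $\A_\Lambda$.} Fix $\phi\in C_c(G)$ and $\gamma\in\Lambda$. By Lemma~\ref{lem:density},
\begin{equation}\label{eq:taun}
\tau_n(\phi^Hu_\gamma)=\int\phi(yg_n)\,\psi_{n,q_{g_n}(y,\sigma)}(\gamma)\,dm_n(y,\sigma).
\end{equation}
The integrands are uniformly bounded and supported on one compact set. If $\gamma\in E$, the second factor is $\tr\sigma(\gamma)$, so~\eqref{eq:taun} converges to~\eqref{eq:tauY}. We have to show that the limit is zero for $\gamma\notin E$.

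Assume $\gamma\notin R$. By Lemma~\ref{lem:exact}, applied to the trivial subgroup, $\tau_n$ is a character of $\Lambda\ltimes_rC_0(F/H^{g_n})$. Applying Corollary~\ref{cor:support} to $F$, $\Lambda$ and $H^{g_n}$, we see that only the points $y$ with $\gamma\in H_a^{yg_n}$ contribute to~\eqref{eq:taun}. These are the zeros of
$$
p_n(y):=p(g_n^{-1}y^{-1}\gamma yg_n),
$$
where $p$ is a polynomial with zero set $H_a$. The functions $p_n$ on $F$ are polynomials of bounded degree in the entries of $y$ and $y^{-1}$, and they are nonzero for large $n$ by the definition of $R$. The images of the measures $m_n$ in $F$ converge to a Haar measure. By Lemma~\ref{lem:zeros}, \eqref{eq:taun} tends to zero.

Assume $\gamma\in R\setminus E$, and take $\eps>0$. By Lemma~\ref{lem:nilpotent} there is a finite set $\Phi\subset M\setminus D$, independent of $n$, such that the second factor in~\eqref{eq:taun} has modulus less than $\eps$ at almost all points where $\sigma(b)\ne1$ for every $b\in\Phi$. It is therefore enough to show, for $b\in M\setminus D$, that the $m_n$-measure of the set $\{\sigma(b)=1\}$ within any compact set tends to zero.

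Translating by $k_n^{-1}$ we turn $m_n$ into measures on $Z$, which still converge to $m$. By~\eqref{eq:action}, our set becomes
\begin{equation}\label{eq:bad}
\{(y,\sigma)\in Z:\sigma(b)\,e^{2\pi i(yv_n)(b)}=1\}.
\end{equation}
For large $n$ this is not all of $Z$, by~\eqref{eq:maximal}. Since $Z$ is connected and the equation is analytic, the set then has empty interior. Every point of $Z$ has a connected relatively compact neighbourhood $O$ on which $\sigma(b)=e^{2\pi i\alpha}$ for an analytic function $\alpha$ with values in an interval of length $1/2$. As $v_n\to0$, there is an integer $j$ such that, for large $n$, the part of~\eqref{eq:bad} in $O$ is the zero set of the function
$$
\alpha(y,\sigma)+(yv_n)(b)-j.
$$
These functions are nonzero and lie in a fixed finite dimensional space. Lemma~\ref{lem:zeros} completes the step.

\smallskip
\emph{Step 4: norms.} Assume that, along a subsequence, points $z_n\in q_{g_n}(Z_n)$ converge to $z$ in $G/H\times T$. Using a local section of $G\to G/H$ we can write $z_n=q_{g_n}(w_n)$, where $w_n\in Z_n$ and $w_n\to w$ in $F\times T$. Since $w_nk_n^{-1}\in Z$, we get $w\in Z$ and $z\in q_g(Z)=\Omega$.

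Let $X^E\subset G/H$ be the set of fixed points of $E$. For $c\in A_E$, the norm of $c$ in the representation $(x,\sigma)$ is a continuous function on $X^E\times T$ vanishing at infinity, and $\|c+P_n\|$ is its supremum over $q_{g_n}(Z_n)$. Hence $\|c+P_n\|\to0$ if $c$ vanishes on $\Omega$. By Lemma~\ref{lem:kernel} such elements generate $\ker\tau_Y$. It follows that the C$^*$-seminorm $\limsup_n\|a+\Mat_k(P_n)\|$ on $\Mat_k(A_\Lambda)$ vanishes on $\Mat_k(\ker\tau_Y)$. Therefore
\begin{equation}\label{eq:limsup2}
\limsup_n\|a+\Mat_k(P_n)\|\le\|a+\Mat_k(\ker\tau_Y)\|\qquad(k\ge1,\ a\in\Mat_k(A_\Lambda)).
\end{equation}

Finally, the original characters are $\Ind^\Gamma_\Lambda\tau_n$. Put $\tau:=\Ind^\Gamma_\Lambda\tau_Y$. The family $(\gamma F)_{\gamma\in\Gamma/\Lambda}$ is locally finite and $g_n\to g$, so a compact subset of $G/H$ meets $\gamma(X_g\cup\bigcup_nX_{g_n})$ for only finitely many cosets $\gamma\Lambda$. Thus, for $a\in\A_\Gamma$, there is one finite block outside of which the matrix~\eqref{eq:matrix} vanishes modulo $\ker\tau_Y$ and modulo all $P_n$. Step~3 now shows that the original characters converge to $\tau$. Inequality~\eqref{eq:limsup2} gives~\eqref{eq:limsup} for $a\in\A_\Gamma$, hence for all $a\in A$.
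\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Assume a net of traces $\tau_i$ converges to a trace $\tau$. For $a,b\in\A_\Gamma$ we have $\tau_i(b^*a^*ab)\le\|a+\ker\tau_i\|^2\tau_i(b^*b)$. As $\A_\Gamma$ is dense both in $A$ and in the GNS-space of $\tau$, it follows that
\begin{equation}\label{eq:liminf}
\|a+\ker\tau\|\le\liminf_i\|a+\ker\tau_i\|\qquad(a\in A).
\end{equation}
Together with Proposition~\ref{prop:limit}, applied to all subsequences, this proves the first part of the theorem. It also shows that a trace in the closure of $\Sigma$ vanishes on the intersection of the kernels of the elements of $\Sigma$. This gives (2)$\Rightarrow$(1).

Conversely, assume (1). Since $\Prim A$ is second countable, there are $\tau_n\in\Sigma$ with $\ker\tau_n\to P$, and we may assume that $\tau_n\to\tau$. The norm functions on $\Prim A$ are lower semicontinuous, so
$$
\|a+P\|\le\lim_n\|a+\ker\tau_n\|=\|a+\ker\tau\|\qquad(a\in A).
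$$
Hence $\ker\tau\subset P$.
\end{proof}

\section{Two actions of \texorpdfstring{$\SL_d(\Z)$}{SL(d,Z)}}\label{sec:examples}

In this section $G=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$.

\subsection{The action on \texorpdfstring{$\SL_d(\R)/U_d(\R)$}{G/U}}
Let $H=U_d(\R)$. By a result of Dani~\cite{Da}, see also \cite[Section~2.3]{AM}, the closures of the $H$-orbits in $\Gamma\backslash G$ have the form $\Gamma Fg$. Here $g$ is diagonal, and $F$ is the group of block upper triangular matrices, for some decomposition $d=d_1+\dots+d_k$, whose diagonal blocks have determinant one. Denote by $F_u$ the unipotent radical of $F$.

\begin{prop}
Every character of $\SL_d(\Z)\ltimes C_0(\SL_d(\R)/U_d(\R))$ is induced from a trace on $A_\Lambda$ of the form
$$
\phi^Hu_\gamma\mapsto1_{E_0}(\gamma)\,\theta(\gamma)\int_F\phi(yg)\,e^{2\pi i(y\xi)(\gamma)}\,dy.
$$
Here $F$ and $g$ are as above, $\Lambda\subset\Gamma\cap F$ has finite index, $E_0\subset F_u$ is a normal subgroup of $\Lambda$, the function $\theta$ is a $\Lambda$-invariant normalized trace of a finite dimensional unitary representation of $E_0$, and $\xi\in\Hom(E_0,\R)$ is fixed by $U_d(\R)$.
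\end{prop}

\begin{proof}
By the proof of Theorem~\ref{thm:A}, the character is induced from a trace $\tau_Y$ with $F$ and $g$ as above, $E\subset R_g\subset F_u$ and connected $Z$. Write $Z=(e,\sigma)L$, where $L\subset V\rtimes F$ contains $H^g=H$ and projects onto $F$. The intersection $V_0$ of $V$ with the Lie algebra $\mathfrak l$ of $L$ is $F$-invariant, and $\mathfrak l/V_0$ is the graph of a cocycle $c\colon\mathfrak f\to V/V_0$ that vanishes on $\mathfrak h$.

Since $c$ vanishes on the ideal $\mathfrak f_u\subset\mathfrak h$, it is a cocycle on the semisimple algebra $\mathfrak f/\mathfrak f_u$ with values in the $\mathfrak f_u$-invariant vectors. By Whitehead's lemma, used in the same way in \cite[Section~5.2]{CN2}, it is the coboundary of a vector $\xi\in V/V_0$. This vector is fixed by $H$, and
$$
L=\{(v,y):v\in y\xi-\xi+V_0\}.
$$
Let $E_0\subset E$ be the common kernel of the elements of $V_0$, and view $\xi$ as a homomorphism on $E_0$. In~\eqref{eq:tauY}, integrate first over the fiber of $Z$ at $y$, which is a $V_0$-orbit. The result is zero for $\gamma\notin E_0$. For $\gamma\in E_0$ it is $\phi(yg)\theta(\gamma)e^{2\pi i(y\xi)(\gamma)}$, where $\theta:=e^{-2\pi i\xi}\tr\sigma|_{E_0}$. Invariance of $\theta$ follows from that of $Z$.
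\end{proof}

For $d=3$ and $F\cong\SL_2(\R)\ltimes\R^2$, we can take $E_0=\Z^2$, a homomorphism $\theta\colon\Z^2\to\T$ of order $q$, and $\xi=t\xi_0$ for a fixed highest weight vector $\xi_0$. We can also take $E_0$ trivial. This explains the parameter space $(\N\times\R)\cup\{\infty\}$ in \cite[Section~5]{CN2}. For fixed $g$, the induced traces tend to the one with trivial $E_0$ as $q\to\infty$, by equidistribution of torsion points, and as $|t|\to\infty$, by the Riemann--Lebesgue lemma.

\subsection{The linear action}
Let $H\cong\SL_{d-1}(\R)\ltimes\R^{d-1}$ be the stabilizer of the first basis vector $e_1$, so that $G/H=\R^d\setminus\{0\}$. This action is not amenable for $d\ge3$. To avoid the center of $\SL_{d-1}(\R)$ we take $d$ even, so that $H_a=\R^{d-1}$. Let $\bar\N=\N\cup\{\infty\}$ be the one-point compactification of the set of positive integers.

\begin{prop}
For even $d\ge4$, the primitive spectrum of $\SL_d(\Z)\ltimes_rC_0(\R^d\setminus\{0\})$ can be identified with $\{0\}\sqcup\big((0,+\infty)\times\bar\N\big)$. Its proper closed subsets are the sets $C\subset(0,+\infty)\times\bar\N$ that are closed in the product topology, have first coordinate bounded away from zero, and contain $\{t\}\times\bar\N$ whenever they contain $(t,\infty)$.
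\end{prop}

\begin{proof}
The only nontrivial $H$-invariant subspace of $\mathfrak g/\mathfrak h\cong\R^d$ is $\R e_1$, and it corresponds to a nonunimodular group. Hence a homogeneous trace has either $F=G$ or $F=H^g$. In the first case $R_g$ is trivial, and we get the faithful trace $\tau_0$ defined by the Lebesgue measure.

In the second case the line $\R ge_1$ is the space of fixed vectors of $\Gamma\cap H^g$, by Lemma~\ref{lem:borel}, so it is rational. The support of the trace is therefore the discrete orbit of $te_1$ for a unique $t>0$, with stabilizer $\Lambda=\SL_{d-1}(\Z)\ltimes\Z^{d-1}$. The characters with this support are induced from multiples of the extremal tracial states on $C^*_r(\Lambda)$. By Corollary~\ref{cor:support} these states vanish off $\Z^{d-1}$, so they correspond to the ergodic $\SL_{d-1}(\Z)$-invariant probability measures on $\T^{d-1}$. As is well known, these are the Haar measure and, for $q\in\N$, the uniform measure on the points of order $q$. Denote the corresponding characters by $\tau_{t,\infty}$ and $\tau_{t,q}$. By Theorem~\ref{thm:A} we have found all primitive ideals.

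The hull of $\ker\tau_{t,\infty}$ is $\{t\}\times\bar\N$, since the canonical trace on $C^*_r(\Lambda)$ is faithful. For finite $q$ the hull of $\ker\tau_{t,q}$ is a single point, as one sees by comparing supports in $\T^{d-1}$.

By Theorem~\ref{thm:B} it remains to find the limits of the sequences $(\tau_{t_n,q_n})_n$. If $t_n\to+\infty$, the supports leave every compact set and the limit is zero. If $(t_n,q_n)\to(t,q)$ in $(0,+\infty)\times\bar\N$, the limit is $\tau_{t,q}$, since the points of order $q$ equidistribute as $q\to\infty$. Finally, assume $t_n\to0$. The supports contain the vectors $t_n(ke_1+e_2)$, $k\in\Z$, so they accumulate at every point of $\R e_1$. By Theorem~\ref{thm:B}, any limit is then a homogeneous trace with nondiscrete support, so it equals $\tau_0$.
\end{proof}

\end{document}
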